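\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dt}{\frac{d}{dt}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotically sharp non-collapsing]{Asymptotically sharp non-collapsing of volume for the Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10; Secondary 53D12, 49Q15}
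\keywords{Lagrangian mean curvature flow, almost calibrated, mass drop, tilt excess}

\begin{abstract}
Smoczyk showed that a reparametrized mean curvature flow of almost calibrated Lagrangians changes the measure of a set by a bounded factor. We prove that over short time intervals this factor tends to $1$ at a polynomial rate, outside a set of polynomially small measure and uniformly up to the singular time. We also show that no mass is lost at the singular time, and that the tangent flow at that time is unique outside a set of positive codimension. Nothing is assumed about the singularities or their multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,J,g_N)$ be a Calabi-Yau manifold of complex dimension $m\ge2$ with parallel holomorphic volume form $\Upsilon$. An oriented Lagrangian immersion $F:M\to N$ with volume form $d\mu$ satisfies
$$F^*\Upsilon=e^{i\alpha}d\mu,$$
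where $\alpha$ is the Lagrangian angle. The immersion is \emph{almost calibrated} if, after multiplying $\Upsilon$ by a constant phase, one can take $|\alpha|<\pi/2$. For closed $M$, the bound $\cos\alpha\ge\epsilon:=\min_{M\times\{0\}}\cos\alpha$ persists under the mean curvature flow. By work of Wang \cite{wang}, Chen and Li \cite{chenli} and Neves \cite{neves}, such a flow has no type-I singularities, and its tangent flows are unions of special Lagrangian cones, possibly with multiplicity.

Smoczyk \cite{smoczyk} discovered that the reparametrized flow
\begin{equation}\label{flow}
\dt F=H-\tan\alpha\cdot JH\tag{$\ast$}
\end{equation}
preserves the form $\cos\alpha\,d\mu$. This gives his non-collapsing theorem: the induced measures satisfy
\begin{equation}\label{old}
\epsilon\,\vol_s(\Omega)\le\vol_t(\Omega)\le\epsilon^{-1}\vol_s(\Omega)
\end{equation}
for all measurable $\Omega\subset M$ and all $s,t$ in the interval of existence $[0,T)$. The results of \cite{smoczyk} on translators were recently extended in \cite{mss}, but we know of no later improvement of \eqref{old}.

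The factor in \eqref{old} does not improve when $s$ and $t$ are close. The estimate therefore allows the volume form to oscillate without a limit as $t\to T$. It also allows the limit current to have less mass than $\lim_{t\to T}\vol_t(M)$. Such losses of mass are a familiar difficulty for weak mean curvature flows. Metzger and Schulze \cite{ms} excluded mass drop for mean convex hypersurfaces, and Payne \cite{payne} related it to higher multiplicity. For Lagrangian flows the singular time is understood in detail near certain tangent flows of multiplicity one, see Lotay, Schulze and Sz\'ekelyhidi \cite{lss}, Li and Sz\'ekelyhidi \cite{ls}, and Chang, Qiu and Zhang \cite{cqz}. Stolarski \cite{stolarski} describes it for general flows with $H\in L^\infty_tL^p_x$, $p>m$. Our main theorem needs no hypothesis of either kind.

\begin{thma}
Let $F:M\times[0,T)\to N$, $T\le\infty$, be a smooth solution of \eqref{flow}, where $M$ is closed and $F_0$ is an almost calibrated Lagrangian immersion. If $N$ is not compact, assume that the flow stays in a compact subset. Then there are constants $C,\gamma>0$ with the following properties.
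\begin{enumerate}[\rm(a)]
\item For all measurable $\Omega\subset M$ and all $s,t\in[0,T)$,
$$|\vol_t(\Omega)-\vol_s(\Omega)|\le C\,|t-s|^\gamma\,\vol_0(\Omega)^{1/2}.$$
\item For every bounded interval $I\subset[0,T)$ there is a set $Y_I\subset M$ with $\vol_0(Y_I)\le C|I|^\gamma$ such that
$$e^{-|I|^\gamma}\vol_s(\Omega)\le\vol_t(\Omega)\le e^{|I|^\gamma}\vol_s(\Omega)$$
for all $s,t\in I$ and all measurable $\Omega\subset M\setminus Y_I$.
\item If $T<\infty$, the volume forms converge almost everywhere and in total variation to a measure $\vol_T$ as $t\to T$, and \eqref{old}, {\rm(a)} and {\rm(b)} hold on $[0,T]$.
\end{enumerate}
\end{thma}

The second theorem identifies $\vol_T$ with the mass of the limit, and gives non-collapsing for the images in $N$. Convergence in $L^2$ refers to an isometric embedding into Euclidean space.

\begin{thmb}
In the situation of Theorem A let $T<\infty$.
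\begin{enumerate}[\rm(a)]
\item As $t\to T$, the maps $F_t$ converge almost everywhere to a map $F_T$, and their oriented tangent planes converge in $L^2(M)$. The immersions converge as oriented varifolds to an integral cycle $L_T$ with mass measure $(F_T)_*\vol_T$. In particular,
$$0\le\vol_t(M)-\mathbf M(L_T)\le C(T-t)^\gamma.$$
\item $\mathcal H^m(F_t(\Omega))\ge C^{-1}\vol_0(\Omega)$ for all measurable $\Omega\subset M$ and all $t\in[0,T]$.
\item For all $x\in\spt L_T$ outside a set of Hausdorff dimension at most $m-\gamma$, the tangent flow at $(x,T)$ is unique and is a fixed plane with integer multiplicity.
\end{enumerate}
\end{thmb}

\begin{remark}\label{rem}\leavevmode
\begin{enumerate}[(i)]
\item The exceptional set in Theorem A(b) can be removed if one accepts a non-local reparametrization. For connected $M$, follow Moser's method and use the velocity $H+\nabla f$, where $\Delta f$ is $|H|^2$ minus its mean value. Then all sets shrink by the same factor. So Theorem A(a) for $\Omega=M$ and \eqref{old} give, for all measurable $\Omega$ and $s\le t$,
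$$\max\{\epsilon,\,1-C(t-s)^\gamma\}\vol_s(\Omega)\le\vol_t(\Omega)\le\vol_s(\Omega).$$
\item Theorem A(a) and Theorem B hold in any Riemannian manifold, for flows of closed submanifolds that stay in a compact set and satisfy $F_t^*\Psi\ge\epsilon\,d\mu_t$ for some closed $m$-form $\Psi$. The reparametrization is given in Section \ref{sec4}. This includes symplectic surfaces in compact K\"ahler-Einstein surfaces on finite time intervals, see \cite{wang}.
\item White's stratification \cite{white} gives \emph{some} planar tangent flow outside a set of dimension $m-1$ in each time slice, but no uniqueness. The results of Liu and Workman \cite{lw} concern almost every point of space-time, so they do not apply to a prescribed slice. For static flows, a regularity theorem much stronger than Theorem B(c) is given in the preprint \cite{openai}.
\item The exponent $\gamma$ comes from a compactness argument and is not explicit. We do not prove partial smoothness of $L_T$, which for surfaces is asked for in \cite[Question 7.1]{nevessurvey}.
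\end{enumerate}
\end{remark}

Both theorems follow from a local, scale invariant estimate. Fix $n>m\ge2$ and $\epsilon,\Lambda>0$. Let $M$ be an oriented $m$-manifold without boundary, and let $F:M\times[-1,0]\to\R^n$ be a smooth proper map such that each $F_t$ is an immersion. Write $\mu_t$ for the induced measure and $\xi$ for the unit tangent $m$-vector. In integrals and measures, a subset of $\R^n$ stands for its preimage under $F_t$. We call $F$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] the normal velocity is $V=H+Z$ with $\zeta:=\sup|Z|\le1$;
\item[(A2)] $\mu_t(B_r(x))\le\Lambda r^m$ for all $x$, $r$ and $t$;
\item[(A3)] there is a constant unit $m$-vector $\psi$ with $\langle\xi,\psi\rangle\ge\epsilon$ on $F^{-1}(B_1)$.
\end{enumerate}
Put $Q_r(x)=B_r(x)\times[-r^2,0]$. The \emph{excess} is defined by
$$E(x,r;\xi_0)^2=r^{-m-2}\iint_{Q_r(x)}\tfrac12|\xi-\xi_0|^2\,d\mu_t\,dt,\qquad E(x,r)=\min_{\xi_0}E(x,r;\xi_0),$$
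where $\xi_0$ ranges over the simple unit $m$-vectors.

\begin{thmc}
There are $\beta\in(0,1)$ and $C$, depending only on $m,n,\epsilon,\Lambda$, such that every admissible flow satisfies
$$\int_{B_{1/2}}E(x,r)^2\,d\mu_0(x)+\int_{-r^2}^0\int_{B_{1/4}}|H|^2\,d\mu_t\,dt\le Cr^\beta\qquad\text{for }0<r\le1.$$
\end{thmc}

\begin{example}
The condition $\cos\alpha>0$ without a uniform bound gives no such estimate. Let $\Gamma\subset\mathbb C$ be the grim reaper. The Lagrangians $\lambda\Gamma\times\R^{m-1}$ translate with speed $1/\lambda$, have $\cos\alpha>0$, and satisfy (A2) uniformly in $\lambda$. Suppose the tip reaches the origin at time $0$. As $\lambda\to0$, the integral of $|H|^2$ over $B_{1/4}\times[-\lambda/8,0]$ stays above a positive constant.
\end{example}

Tilt decay at almost every point of a fixed integral varifold goes back to Brakke \cite[Chapter 5]{brakke}. It requires control of the first variation, which we do not have uniformly on time slices. Instead we use a covering argument whose main step is Proposition \ref{prop}. Several of our tools are known. Lemma \ref{energy} is a localized form of the calibration energy identity of Miura and Rupp \cite{mr}. The isoperimetric argument in Lemma \ref{iso} follows Neves \cite{neves}. The selection of almost self-similar scales and the cone splitting come from Cheeger, Haslhofer and Naber \cite{chn}. The $BV$ estimate for slices is due to Jerrard and Soner \cite{js} and Ambrosio and Kirchheim \cite{ak}, and was applied to currents of small excess by De Lellis and Spadaro \cite{ds}.

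\section{Basic notations and estimates}

In this section and the next all flows are admissible, and the positive constants $c,C$ depend only on $m,n,\epsilon,\Lambda$. We put $L_t=F_t(M)$. Note that $E(x,r;\xi_0)^2\le2\Lambda$. Admissibility is preserved by rotations, and by parabolically rescaling a cylinder $Q_r(x)\subset Q_1(0)$ to unit size. The rescaled flow has forcing term at most $r\zeta$.

Let $P$ be the orthogonal projection onto the tangent plane. For an affine $m$-plane $\Pi$ let $P_\Pi$ be the projection onto its direction, and orient $\Pi$ by $\xi_\Pi$ with $\langle\xi_\Pi,\psi\rangle\ge0$. The quantity $|P-P_\Pi|$ is comparable to $\min|\xi\pm\xi_\Pi|$, and (A3) gives $|\xi+\xi_\Pi|\ge\epsilon$. Hence
\begin{equation}\label{orient}
|\xi-\xi_\Pi|\le C|P-P_\Pi|\qquad\text{in }B_1.
\end{equation}
For compactly supported functions $f$ and $m$-forms $\omega$ on $\R^n$ we have
\begin{equation}\label{var}
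\dt\int f\,d\mu_t=\int\bigl(df(V)-f\langle H,V\rangle\bigr)d\mu_t,\qquad
\dt\int F_t^*\omega=\int d\omega(V\wedge\xi)\,d\mu_t.
\end{equation}

Put $\rho_x=(-4\pi t)^{-m/2}e^{|F-x|^2/4t}$ and $S_x=H-(F-x)^\perp/2t$. With the forcing term, Huisken's monotonicity formula \cite{huisken} reads
\begin{equation}\label{mono}
\dt\int f\rho_x\,d\mu_t\le-\int f\rho_x\langle S_x,S_x+Z\rangle\,d\mu_t\le\frac12\int f\rho_x(\zeta^2-|S_x|^2)\,d\mu_t.
\end{equation}
It holds for $f=1$, where (A2) justifies the usual cut-off. For compact $M$ it also holds for every $f\ge0$ with $(\partial_t-\Delta)f\le0$ in the normal parametrization. Thus the scale invariant quantity
$$W(x;a,b)=\int_{-b^2}^{-a^2}\int|S_x|^2\rho_x\,d\mu_t\,dt$$
satisfies
\begin{equation}\label{Wbound}
W(x;0,1)\le C_1=C_1(m,\Lambda).
\end{equation}

\begin{lemma}\label{energy}
Let $r\le1$ and $e=\frac12|\xi-\xi_0|^2=1-\langle\xi,\xi_0\rangle$. Then
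$$\sup_{-r^2/4\le t\le0}\int_{B_{r/2}(x)}e\,d\mu_t+\iint_{Q_{r/2}(x)}|H|^2\,d\mu_t\,dt\le Cr^m\bigl(E(x,r;\xi_0)^2+\zeta^2r^2\bigr).$$
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be supported in $B_r(x)$ and equal to $1$ on $B_{r/2}(x)$, with $|d\phi|\le C/r$. Let $v_1,\dots,v_m$ be an oriented orthonormal tangent frame, and let $\xi_i$ be obtained from $v_1\wedge\dots\wedge v_m$ by replacing $v_i$ with $V$. We use \eqref{var} with $f=\phi^2$ and $\omega=\phi^2\langle\cdot,\xi_0\rangle$ and subtract:
$$\dt\int\phi^2e\,d\mu_t=\int\Bigl(-\phi^2\langle H,V\rangle+e\,d\phi^2(V)+\sum_id\phi^2(v_i)\langle\xi_i,\xi_0\rangle\Bigr)d\mu_t.$$
Since $\xi_i\perp\xi$, we have $|\langle\xi_i,\xi_0\rangle|\le|V|\sqrt{2e}$. Also $e\le2$. Young's inequality therefore gives
$$\dt\int\phi^2e\,d\mu_t+\frac12\int\phi^2|H|^2d\mu_t\le C\int\bigl(|d\phi|^2e+\zeta^2\phi^2\bigr)d\mu_t.$$
Integrate from a time in $[-r^2,-r^2/4]$ at which $\int_{B_r(x)}e\,d\mu_t\le2r^mE(x,r;\xi_0)^2$.
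\end{proof}

\begin{lemma}\label{iso}
There is $\kappa=\kappa(m,n,\epsilon)>0$ such that the following holds for $B_R(x)\subset B_1$.
\begin{enumerate}[\rm(a)]
\item If $U\subset M$ is open with smooth boundary and $\mu_t(U\cap B_R(x))\le\kappa R^m$, then
$$\mu_t(U\cap B_{R/2}(x))^{(m-1)/m}\le C\operatorname{area}_t(\partial U\cap B_R(x)).$$
\item If $x\in L_t$, then $\mu_t(B_R(x))\ge\kappa R^m$.
\item If $R\le1/2$, $s,t\in[-cR^2,0]$ and $x\in L_s$, then $\mu_t(B_R(x))\ge cR^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $v(r)=\mu_t(U\cap B_r(x))$ and $a=\operatorname{area}_t(\partial U\cap B_R(x))$. For almost every $r<R$, the current defined by $F_t$ on $U\cap B_r(x)$ has boundary mass at most $a+v'(r)$. By the isoperimetric inequality for integral cycles \cite[\S30]{simon}, this boundary has a compactly supported filling of mass at most $C(a+v')^{m/(m-1)}$. The exact form $\langle\cdot,\psi\rangle$ has the same integral over both currents. So (A3) gives
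$$v^{(m-1)/m}\le C_2(a+v').$$
If $v(R/2)^{(m-1)/m}>2C_2a$, then $(v^{1/m})'\ge1/(2mC_2)$ almost everywhere on $[R/2,R]$. Hence $v(R)>\kappa R^m$ with $\kappa=(4mC_2)^{-m}$.

(b) Apply (a) to $U=M$.

(c) Let $0\le\phi\le1$ be a cut-off for $B_R(x)$ as in the previous proof. By (b) and (A3), $\int\phi\langle\xi,\psi\rangle d\mu_s\ge\epsilon\kappa(R/2)^m$. Lemma \ref{energy} gives $\iint_{Q_R(x)}|V|^2\le CR^m$. So by \eqref{var} and the Cauchy-Schwarz inequality, the integral changes by at most $C|t-s|^{1/2}R^{m-1}$ between the times $s$ and $t$.
\end{proof}

The next lemma turns closeness to a plane in measure into a bound for the tilt.

\begin{lemma}\label{tilt}
There is $c_0=c_0(m,n,\epsilon)\in(0,1)$ with the following property. Let $B_R(x)\subset B_1$, let $\Pi$ be an affine $m$-plane, and let $h>0$ and $\delta\le c_0$. If
$$\mu_t\bigl(B_R(x)\cap\{\dist(\cdot,\Pi)>hR\}\bigr)\le\delta R^m,$$
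then
$$\int_{B_{c_0R}(x)}|P-P_\Pi|^2d\mu_t\le Ch^2R^m+C\int_{B_R(x)}\bigl(\delta^{1/m}|P-P_\Pi|^2+R^2|H|^2\bigr)d\mu_t.$$
\end{lemma}

\begin{proof}
We may assume $B_R(x)=B_1$. Take $c_0=\min\{2^{-m^2}\kappa,2^{-m-2}\}$. The function $w=(\dist(F_t,\Pi)-h)_+$ satisfies $|\nabla w|\le|P-P_\Pi|$. We claim that
\begin{equation}\label{sob}
\int_{B_{2c_0}}w^2d\mu_t\le C\delta^{1/m}\int_{B_1}|\nabla w|^2d\mu_t.
\end{equation}
Let $k=m/(m-1)$, $1\le p\le2$ and $2^{-m}\le r\le1$. Apply Lemma \ref{iso}(a) to the superlevel sets of $w^p$. The coarea formula and Minkowski's inequality give
$$\|w^p\|_{L^k(B_{r/2})}\le C\int_{B_r}w^{p-1}|\nabla w|\,d\mu_t.$$
This proves \eqref{sob} if its right hand side vanishes. Otherwise multiply $w$ by a constant so that $\int_{B_1}|\nabla w|^2=1$. The last integral is then at most $C$ for $p=1$. In general it is at most $C(1+\int_{B_r}w^p)^{1/2}$, because $2p-2\le p$. We use this for $p=1,k,k^2,\dots$ as long as $p<2$, halving $r$ each time. Since $k^m>2$, we obtain $\int_{B_{2^{-m}}}w^2\le C$. One more step with $p=2$ bounds $\|w^2\|_{L^k(B_{2c_0})}$, and H\"older's inequality gives \eqref{sob}.

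The lemma now follows from the standard inequality
$$\int_{B_r}|P-P_\Pi|^2d\mu_t\le C\int_{B_{2r}}\bigl(r^{-2}\dist(\cdot,\Pi)^2+r^2|H|^2\bigr)d\mu_t$$
with $r=c_0$. It is obtained by inserting the field $\phi^2(1-P_\Pi)(F-z)$, $z\in\Pi$, into the first variation formula, see \cite[\S22]{simon}.
\end{proof}

We write points of $\R^n=\R^m\times\R^{n-m}$ as $z=(\bar z,y(z))$.

\begin{lemma}\label{height}
Let $\xi_0$ orient $\R^m\times\{0\}$ and suppose that $\zeta^2+E(0,1;\xi_0)^2+W(0;\frac14,\frac12)\le\sigma\le1$. Then $|y|\le C\sigma^{1/(2m+4)}$ on $L_t\cap B_{1/4}$ for all $t\in[-\frac14,0]$.
\end{lemma}

\begin{proof}
By Lemma \ref{energy}, $\iint_{Q_{1/2}(0)}(|H|^2+|V|^2)\le C\sigma$. On $B_{1/2}\times[-\frac14,-\frac1{16}]$ we have $\rho_0\ge c$ and
$$|y|\le|F^\perp|+C\sqrt e\le C(|S_0|+|H|+\sqrt e).$$
Hence $\int_{B_{1/2}}|y|^2d\mu_t\le C\sigma$ at some time in this interval. Applying \eqref{var} to $|y|^2$ times a cut-off, we get $\int_{B_{3/8}}|y|^2d\mu_t\le C\sqrt\sigma$ for all $t\in[-\frac14,0]$. If $z\in L_t\cap B_{1/4}$, then by Lemma \ref{iso}(b) the ball of radius $|y(z)|/2$ about $z$ contributes at least $c|y(z)|^{m+2}$ to this integral.
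\end{proof}

\section{Decay of the excess}

The excess need not decay at a given point. We show that it decays on average over any set of points at which the flow is almost self-similar down to a scale of order $E^2$. This scale is far below the typical height $E$, so all sheets of the flow must nearly meet at such points.

\begin{proposition}\label{prop}
There is $\theta=\theta(m,n,\epsilon,\Lambda)\in(0,\frac16]$ with the following property. Suppose that $E:=E(0,1)>0$, that $\zeta\le\theta E$, and that $0\in G\subset L_0\cap B_{1/16}$ with
$$W(x;\theta E^2,1)\le\theta\qquad\text{for all }x\in G.$$
Then there are finitely many $x_i\in G$ and $r_i\in[\theta E^2,\frac14]$ such that
$$G\subset\bigcup_iB_{r_i/16}(x_i),\qquad\sum_ir_i^{m-\theta}E(x_i,r_i)\le E.$$
\end{proposition}

\begin{proof}
Suppose there is a sequence of counterexamples with $\theta=\theta_j\to0$. We pass to subsequences freely, take $j$ large, and mostly omit the index $j$. After an orthogonal change of coordinates, $E=E(0,1;\xi_0)$ for the standard orientation $\xi_0$ of $\R^m\times\{0\}$. With $e=1-\langle\xi,\xi_0\rangle$, Lemma \ref{energy} gives
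\begin{equation}\label{basic}
\sup_{-1/4\le t\le0}\int_{B_{1/2}}e\,d\mu_t+\iint_{Q_{1/2}(0)}|H|^2d\mu_t\,dt\le CE^2.
\end{equation}
Consequently, for $\lambda\le\frac14$ and every $\lambda/16$-separated set $\{x_i\}\subset G$,
\begin{equation}\label{pack}
\sum_i\lambda^mE(x_i,\lambda;\xi_0)^2\le CE^2.
\end{equation}

\smallskip\noindent\textit{Step 1. Points where the excess grows quickly.}
Let $G^*$ be the set of $x\in G$ such that
\begin{equation}\label{good}
E(x,\lambda;\xi_0)\le A\lambda^{-1/3}E\qquad\text{for all }\lambda=2^{-k}\in[E^2,\tfrac14].
\end{equation}
For each such $\lambda$, choose a maximal $\lambda/16$-separated set among the points of $G$ where the inequality fails. By \eqref{pack} this set satisfies
$$\sum_i\lambda^{m-\theta}E(x_i,\lambda)\le\frac{\lambda^{1/3-\theta}}{AE}\sum_i\lambda^mE(x_i,\lambda;\xi_0)^2\le\frac CA\lambda^{1/6}E.$$
Fix $A=A(m,n,\epsilon,\Lambda)$ so large that the sum over all dyadic $\lambda$ is at most $E/2$. This takes care of $G\setminus G^*$.

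We may thus assume $G^*\neq\emptyset$. We reach a contradiction if we find $r\in(0,\frac14]$, independent of $j$, and for large $j$ finitely many $x_i\in G^*$ with
\begin{equation}\label{goal}
G^*\subset\bigcup_iB_{r/16}(x_i),\qquad\sum_ir^mE(x_i,r)\le E/4.
\end{equation}
Indeed, $r^{-\theta}\to1$ and $\theta E^2\to0$. We may also assume that the closures of the sets $G^*$ converge in Hausdorff distance to a compact set $K$, and that $E$ converges.

\smallskip\noindent\textit{Step 2. The case $\lim E>0$.}
Suppose that $K$ contains $m+1$ affinely independent points, spanning a plane $\Pi$. Approximate them by $x_0,\dots,x_m\in G^*$. We have $S_{x_i}-S_{x_0}=(x_i-x_0)^\perp/2t$. For fixed $\tau>0$, the kernels $\rho_{x_i}$ have a positive lower bound on $B_1\times[-1,-\tau]$. So the hypothesis on $W$ implies
$$\int_{-1}^{-\tau}\int_{B_1}|P-P_\Pi|^2d\mu_t\,dt\to0.$$
The remaining times contribute at most $C\tau$. By \eqref{orient} we get $E\to0$, which is excluded.

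Hence $K$ lies in an affine $(m-1)$-plane. For fixed $r$ and large $j$, a maximal $r/16$-separated subset of $G^*$ then has at most $Cr^{1-m}$ points. By \eqref{pack} and the Cauchy-Schwarz inequality, $\sum r^mE(x_i,r)\le Cr^{1/2}E$. This gives \eqref{goal} for small $r$.

From now on $E\to0$.

\smallskip\noindent\textit{Step 3. The sheets nearly meet over $G^*$.}
By Lemma \ref{height}, $|y|\to0$ uniformly on $L_t\cap B_{1/4}$ for $t\in[-\frac14,0]$. In particular $K\subset\R^m$. Let $D_r(a)$ denote discs in $\R^m$ and let $D=D_{1/8}(0)$. For $U\subset D$ put
$$\mathcal C(U)=\{z\in B_{1/4}:\bar z\in U\}.$$
For these times, the projection from $F_t^{-1}(\mathcal C(D))$ to $D$ is proper.

We claim that for all $x\in G^*$ and $\lambda\in[E^2,\frac1{64}]$,
\begin{equation}\label{cone}
L_0\cap\mathcal C(D_\lambda(\bar x))\subset B_{2\lambda}(x),\qquad\int_{B_{2\lambda}(x)}e\,d\mu_0\le CE^2\lambda^{m-2/3}.
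\end{equation}
The inequality follows from \eqref{good} and Lemma \ref{energy}, used with a dyadic radius in $[4\lambda,8\lambda)$. To prove the inclusion, suppose $z\in L_0\cap\mathcal C(D_\lambda(\bar x))$ has $d:=|z-x|\ge2\lambda$. Since the heights tend to zero, $d<\frac1{32}$. Choose a dyadic $r\in(4d,8d]$, so that $r\in[E^2,\frac14]$. By \eqref{good} we have $E(x,r;\xi_0)\le AE^{1/3}$, and by hypothesis $W(x;r/4,r/2)\le\theta$. Lemma \ref{height}, rescaled to $Q_r(x)$, gives $|y(z)-y(x)|\le d/2$ for large $j$, uniformly in $x$ and $z$. Hence $|\bar z-\bar x|\ge d/2\ge\lambda$, a contradiction.

\smallskip\noindent\textit{Step 4. The limit over $K$ is single valued.}
Put $u=(y-b)/E$, with a vector $b=b_j$ to be chosen. For a Lipschitz function $\chi(\bar z,u)$ on $D\times\R^{n-m}$, define $\Phi_\chi^t\in L^1(D)$ by
$$\int_Df\,\Phi^t_\chi=\int_{\mathcal C(D)}f(\bar z)\chi(\bar z,u)\,dz^1\wedge\dots\wedge dz^m=\int_{\mathcal C(D)}f\chi\,(1-e)\,d\mu_t$$
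for bounded Borel functions $f$, the form being integrated over the immersion $F_t$. Thus $\Phi^t_\chi$ is the signed sum of $\chi$ over the fibres of the projection. We abbreviate $\Phi_\chi=\Phi_\chi^0$.

The function $\Phi_1$ is a constant integer $q$, the degree of the projection. By \eqref{basic},
\begin{equation}\label{mass}
0\le\mu_0(\mathcal C(U))-q|U|\le CE^2\qquad\text{for Borel sets }U\subset D.
\end{equation}
Lemma \ref{iso}(b) and (A2) now give $1\le q\le C$, so we may assume that $q$ is independent of $j$. Choose $b$ so that the vector valued function $\Phi_u$ has mean value zero.

For open $U\subset D$ and $t\in[-\frac14,0]$ we have
\begin{align}
\operatorname{Var}(\Phi_\chi;U)&\le C\Lip(\chi)\int_{\mathcal C(U)}\bigl(1+E^{-1}\sqrt e\,\bigr)d\mu_0,\label{bv}\\
\int_U|\Phi_\chi^t-\Phi_\chi|&\le C\Lip_u(\chi)\,E^{-1}\int_t^0\int_{\mathcal C(U)}|V|\,d\mu_s\,ds.\label{time}
\end{align}
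Here $\operatorname{Var}$ is the total variation and $\Lip_u$ is the Lipschitz constant in the variable $u$. It suffices to check this for smooth $\chi$. Let $f\in C_c^\infty(U)$. For \eqref{bv}, apply Stokes' theorem to the forms $f\chi\,dz^1\wedge\dots\widehat{dz^i}\dots\wedge dz^m$ and use $|\nabla y|\le C\sqrt e$. For \eqref{time}, apply \eqref{var} to $f\chi\,dz^1\wedge\dots\wedge dz^m$, whose differential contains only the $u$-derivatives of $\chi$. There are no boundary terms because the projection is proper.

By \eqref{bv} and \eqref{basic}, $\operatorname{Var}(\Phi_\chi;D)\le C\Lip(\chi)$. For $x\in G^*$ and $\lambda\in[E^2,\frac1{64}]$, \eqref{bv} and \eqref{cone} give $\operatorname{Var}(\Phi_\chi;D_\lambda(\bar x))\le C\Lip(\chi)\lambda^{m-1/3}$. We deduce that
\begin{equation}\label{leb}
\lambda^{-m}\int_{D_\lambda(\bar x)}\bigl|\Phi_\chi-q\chi(\bar x,u(x))\bigr|\le C\Lip(\chi)\bigl(\lambda^{2/3}+E\bigr).
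\end{equation}
For $\lambda=E^2$ this follows from the inclusion in \eqref{cone} and from (A2), because $|u-u(x)|\le2E$ on $B_{2E^2}(x)$. For larger $\lambda$, apply the Poincar\'e inequality on concentric discs whose radii increase from $E^2$ to $\lambda$ by factors of $2$ (the last one possibly smaller), and sum the geometric series.

The functions $\Phi_u$ are bounded in $BV(D)$. So we may assume $\Phi_u\to qg$ in $L^1(D)$ with $g\in BV(D;\R^{n-m})$. By \eqref{leb} with $\lambda=\frac1{64}$, $u$ is uniformly bounded on $G^*$. Using \eqref{leb} again, $\Phi_\chi$ is bounded in $BV(D)$ for each fixed $\chi$. Let $\Phi$ be any subsequential $L^1$ limit of $\Phi_\chi$. Let $a\in K$ be a Lebesgue point of both $\Phi$ and $g$, and choose $x_j\in G^*_j$ with $x_j\to a$. Letting first $j\to\infty$ and then $\lambda\to0$ in \eqref{leb}, we find that $u(x_j)\to g(a)$ and that $\Phi(a)=q\chi(a,g(a))$. Hence, for every fixed Lipschitz $\chi$ and without passing to a further subsequence,
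\begin{equation}\label{single}
\Phi_\chi\to q\chi(\cdot,g)\qquad\text{in }L^1(K).
\end{equation}

\smallskip\noindent\textit{Step 5. The excess decays in measure on $K$.}
Restrict the measures $E^{-2}e\,d\mu_t\,dt$ and $E^{-2}|H|^2d\mu_t\,dt$ to $\mathcal C(D)\times[-\frac14,0]$ and project them to $\overline D\times[-\frac14,0]$. By \eqref{basic} we may assume that they converge weakly to finite measures $\mathfrak e$ and $\mathfrak h$, and $\mathfrak e(\{t\ge-\tau\})\le C\tau$. For $R\le\frac1{64}$ and $a\in\R^m$ put
\begin{gather*}
\mathfrak e_R(a)=R^{-m-2}\,\mathfrak e\bigl(\overline{D_R(a)}\times[-R^2,0]\bigr),\qquad
\mathfrak h_R(a)=R^{-m}\,\mathfrak h\bigl(\overline{D_R(a)}\times[-R^2,0)\bigr),\\
f_R(a)=\limsup_{j\to\infty}E^{-1}E(a,R).
\end{gather*}
The slice $t=0$, on which $\mathfrak h$ might concentrate, is left out of $\mathfrak h_R$. Fubini's theorem therefore gives
\begin{equation}\label{fub}
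\|\mathfrak e_R\|_{L^1}\le C,\qquad\lim_{R\to0}\|\mathfrak h_R\|_{L^1}=0.
\end{equation}
Such a concentration does not move the flow. Indeed, by \eqref{basic} the times in $[-\tau,0]$ contribute at most $C\sqrt\tau$ to the integral of $E^{-1}|H|$ over $\mathcal C(D)$. We use the Cauchy-Schwarz inequality on $[-R^2,-\tau]$, recall that $\zeta/E\to0$, and let $\tau\to0$. For $a\in K$ this yields
\begin{equation}\label{move}
\limsup_{j\to\infty}E^{-1}\int_{-R^2}^0\int_{\mathcal C(D_R(a))}|V|\,d\mu_t\,dt\le CR^{m+1}\mathfrak h_R(a)^{1/2}.
\end{equation}

By the Calder\'on-Zygmund theorem for $BV$ functions \cite[Theorem 3.83]{afp}, for almost every $a\in K$ there is an affine map $\ell$, with linear part $\nabla g(a)$, such that $\int_{D_R(a)}|g-\ell|=o(R^{m+1})$. Fix such an $a$ and fix $h>0$. Let $\Pi=\Pi_j$ be the plane $\{y=b+E\ell(\bar z)\}$, and let
$$\chi=\min\Bigl\{1,\frac{|u-\ell(\bar z)|}{hR}\Bigr\}.$$
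Then $\chi=1$ wherever $\dist(\cdot,\Pi)>hER$. So for $t\in[-R^2,0]$,
$$\mu_t\bigl(B_R(a)\cap\{\dist(\cdot,\Pi)>hER\}\bigr)\le\int_{D_R(a)}\Phi_\chi^t+CE^2.$$
We replace $\Phi^t_\chi$ by $\Phi_\chi$ using \eqref{time} and \eqref{move}. Then we use \eqref{single} on $D_R(a)\cap K$ and \eqref{mass} on $D_R(a)\setminus K$. This bounds the right hand side by $\delta_R(a)R^m+o(1)$ as $j\to\infty$, uniformly in $t$, where
$$\delta_R(a)=\frac{q\,|D_R(a)\setminus K|}{R^m}+\frac q{hR^{m+1}}\int_{D_R(a)}|g-\ell|+\frac Ch\,\mathfrak h_R(a)^{1/2}.$$
By the Lebesgue density theorem and \eqref{fub}, $\delta_R\to0$ in measure on $K$ as $R\to0$.

Suppose $\delta_R(a)<c_0$. We apply Lemma \ref{tilt} with $hE$ in place of $h$ and any $\delta\in(\delta_R(a),c_0)$, and integrate over $t\in[-c_0^2R^2,-\tau]$. Note that
$$|P-P_\Pi|^2\le C\bigl(e+E^2|\nabla g(a)|^2\bigr).$$
By \eqref{basic}, the remaining times contribute at most $C\tau E^2(1+|\nabla g(a)|^2)$ to the integral of $|P-P_\Pi|^2$. Now use \eqref{orient}, divide by $E^2R^{m+2}$, and let $j\to\infty$, then $\tau\to0$ and $\delta\to\delta_R(a)$. The result is
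$$f_{c_0R}(a)^2\le C\Bigl(h^2+\delta_R(a)^{1/m}\bigl(\mathfrak e_R(a)+|\nabla g(a)|^2\bigr)+\mathfrak h_R(a)\Bigr).$$
Since $h$ is arbitrary, \eqref{fub} shows that $f_R\to0$ in measure on $K$ as $R\to0$.

\smallskip\noindent\textit{Step 6. The covering.}
Let $K_R$ be the $R$-neighbourhood of $K$ in $\R^m$. On $K_R$ we have $f_R^2\le\mathfrak e_R$, so $\|f_R\|_{L^2(K_R)}\le C$. Since $K$ is compact, $|K_R\setminus K|\to0$. Together with Step 5, this gives $\int_{K_R}f_R\to0$ as $R\to0$.

Put $r=R/2$. Choose a maximal $r/32$-separated set $\{a_i\}\subset K$, and points $x_i\in G^*$ that converge to $a_i$ as $j\to\infty$. For large $j$ the balls $B_{r/16}(x_i)$ cover $G^*$, and $Q_r(x_i)\subset Q_R(a)$ for all $a\in D_{r/2}(a_i)$. Thus $\limsup_jE^{-1}E(x_i,r)\le Cf_R(a)$ for these $a$. We average over $a$ and sum over $i$. The discs have bounded overlap, so
$$\limsup_{j\to\infty}E^{-1}\sum_ir^mE(x_i,r)\le C\int_{K_R}f_R.$$
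For small $R$ this gives \eqref{goal} and completes the proof.
\end{proof}

\noindent\textbf{Proof of Theorem C.}
Let $\theta$ be as in Proposition \ref{prop}, and fix an integer $k_0\ge C_1/\theta$. For $0<\eta\le\theta$ put
$$\lambda_k=\eta^{2+k(3+2/\theta)},\quad0\le k\le k_0,\qquad\frac1\beta=2+k_0(3+2/\theta).$$
Let $X$ be the set of $x\in L_0\cap B_{1/2}$ with $E(x,\lambda)\ge\eta$ for all $\lambda\in[\eta^{1/\beta},\eta^2]$. We claim that
\begin{equation}\label{X}
\mu_0(X)\le C\eta.
\end{equation}
By \eqref{Wbound}, $X$ is the union of the sets
$$G_k=\{x\in X:W(x;\lambda_{k+1},\lambda_k)\le\theta\},\qquad0\le k<k_0.$$
Fix $k$. By Lemma \ref{iso}(b) and (A2), a maximal $\lambda_k/16$-separated subset of $G_k$ has at most $C\lambda_k^{-m}$ points. With $r_i=\lambda_k$ it gives a finite cover of $G_k$ by balls $B_{r_i/16}(x_i)$, $x_i\in G_k$, such that
\begin{equation}\label{sum}
\sum_ir_i^{m-\theta}E(x_i,r_i)\le C\lambda_k^{-\theta}.
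\end{equation}
Suppose a ball of the cover has $\eta^{2/\theta}\lambda_k\le r_i\le\lambda_k$. Then
$$\zeta r_i\le\eta^2\le\theta E(x_i,r_i),\qquad\theta E(x_i,r_i)^2r_i\ge\eta^3r_i\ge\lambda_{k+1}.$$
So Proposition \ref{prop}, rescaled to $Q_{r_i}(x_i)$, applies to $G_k\cap B_{r_i/16}(x_i)$. It replaces $(x_i,r_i)$ by finitely many pairs with centres in $G_k$ and radii in $[\lambda_{k+1},r_i/4]$, and the sum in \eqref{sum} does not increase. After finitely many replacements all radii lie in $[\lambda_{k+1},\eta^{2/\theta}\lambda_k)$. Since still $E(x_i,r_i)\ge\eta$, we get
$$\mu_0(G_k)\le\Lambda\sum_ir_i^m\le\Lambda\,\frac{\eta^2\lambda_k^\theta}{\eta}\sum_ir_i^{m-\theta}E(x_i,r_i)\le C\eta.$$
This proves \eqref{X}.

Now let $r=\eta^{1/\beta}/4$. Every $x\in(L_0\cap B_{1/2})\setminus X$ has a radius $\lambda=\lambda(x)\in[4r,\eta^2]$ and a $\xi_0$ with $E(x,\lambda;\xi_0)<\eta$. Fubini's theorem, (A2) and Lemma \ref{energy} give
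$$\int_{B_{\lambda/4}(x)}E(z,r)^2d\mu_0(z)\le\Lambda\sup_{-r^2\le t\le0}\int_{B_{\lambda/2}(x)}\tfrac12|\xi-\xi_0|^2d\mu_t\le C\eta^2\lambda^m.$$
By Vitali's lemma, these points $x$ are covered by a family of such balls for which the balls $B_{\lambda/20}(x)$ are disjoint. For this family $\sum\lambda^m\le C$, by Lemma \ref{iso}(b) and (A2). Together with \eqref{X} we obtain
$$\int_{B_{1/2}}E(z,r)^2d\mu_0(z)\le C\eta\le Cr^\beta$$
for all small $r$.

Finally, for small $r$, Lemma \ref{iso}(c) gives $\mu_0(B_r(x))\ge cr^m$ whenever $x\in L_t\cap B_{1/4}$ and $t\ge-cr^2$. So by Fubini's theorem and Lemma \ref{energy},
\begin{align*}
\int_{-cr^2}^0\int_{B_{1/4}}|H|^2d\mu_t\,dt&\le Cr^{-m}\int_{B_{1/2}}\Bigl(\iint_{Q_r(z)}|H|^2d\mu_t\,dt\Bigr)d\mu_0(z)\\
&\le C\int_{B_{1/2}}\bigl(E(z,2r)^2+r^2\bigr)d\mu_0(z)\le Cr^\beta.
\end{align*}
This proves the theorem for small $r$. For the remaining $r$ it suffices that both integrals in the theorem are bounded by $C$. For the first this follows from (A2), and for the second from \eqref{var} applied to the square of a cut-off.\hfill$\square$

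\section{The reparametrized flow}\label{sec4}

Let $F$ be as in Theorem A and put $\Psi=\operatorname{Re}\Upsilon$. In this section $V$ denotes the mean curvature vector in $N$. For a tangent vector $X$ we have
$$F_t^*(\iota_X\Psi)=\cos\alpha\cdot\iota_Xd\mu_t,\qquad F_t^*(\iota_{JX}\Psi)=-\sin\alpha\cdot\iota_Xd\mu_t.$$
So \eqref{flow} says that
\begin{equation}\label{gauge}
(\partial_tF)^\perp=V,\qquad F_t^*(\iota_{\partial_tF}\Psi)=0.
\end{equation}
For a general closed form $\Psi$ as in Remark \ref{rem}(ii), we take \eqref{gauge} as the definition of the reparametrized flow. Everything below that does not involve $\alpha$ applies to that case as well. By Cartan's formula the measure
$$\nu=F_t^*\Psi=\Psi(\xi)\,d\mu_t$$
is independent of $t$, which is the conservation law of \cite{smoczyk}. From now on constants may depend on the flow, but not on time. The measures $\nu$ and $\mu_t=\vol_t$ are uniformly comparable, and $|\partial_tF|\le C|V|$. Since $\dt\vol_t(M)=-\int|V|^2d\mu_t$, we have
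\begin{equation}\label{kin}
\int_0^T\int_M|\partial_tF|^2d\nu\,dt\le C.
\end{equation}

Embed a compact neighbourhood of the closure of the image of $F$ isometrically into some $\R^n$. Extend $\Psi$ and $\Upsilon$ from that closure to smooth compactly supported forms on $\R^n$. Then $V=H+Z$, where $H$ is now the Euclidean mean curvature and $Z$ is bounded. The bound (A2) holds uniformly in time. For $r\ge1$ this is clear. For $r<1$ it follows from \eqref{mono}, with the kernel centred at $(x,t+r^2)$, between the times $\max\{t-1,0\}$ and $t$.

By uniform continuity of $\Psi$, there is $r_0\in(0,\sqrt T)$ such that the flow becomes admissible, with uniform constants, when any cylinder $B_{r_0}(x)\times[t-r_0^2,t]$ with $r_0^2\le t<T$ is rescaled to unit size. Write $E_t(x,r)$ for the excess on $B_r(x)\times[t-r^2,t]$. Theorem C and a finite covering give
\begin{equation}\label{glob}
\int\mathcal E_{t,r}(z)\,d\mu_t(z)\le Cr^\beta,\qquad\text{where }\mathcal E_{t,r}(z):=E_t(z,r)^2+r^2,
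\end{equation}
for $r\le r_0$ and $t\in[r_0^2,T)$. If $\xi_z$ realizes the minimum in $E_t(z,r)$, then Lemma \ref{energy} gives
\begin{equation}\label{loc}
\int_{B_{r/2}(z)}|\xi-\xi_z|^2d\mu_s\le Cr^m\mathcal E_{t,r}(z)\qquad\text{for }s\in[t-r^2/4,t].
\end{equation}
We write $\xi_t$ for the tangent $m$-vector at time $t$, regarded as a function on $M$.

\begin{lemma}\label{holder}
Let $\delta=\beta/(4m+4\beta)$. For every interval $I=[s,t]\subset[0,T)$,
\begin{gather}
\int_M\bigl(|F_t-F_s|^2+|\xi_t-\xi_s|^2\bigr)d\nu\le C|I|^{2\delta},\label{gauss}\\
\int_M\bigl(\osc_I\alpha(p,\cdot)\bigr)^2d\nu(p)\le C|I|^{2\delta}.\label{osc}
\end{gather}
\end{lemma}

\begin{proof}
The integrands are bounded, and the flow is smooth on $[0,r_0^2]$. So we may assume that $t\ge r_0^2$ and that $\tau=|I|$ is small. Put $r=\tau^{1/2-\delta}$. Then $r\le r_0$, $2\tau\le r^2/4$, and
\begin{equation}\label{exp}
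\tau r^{-2}=\tau^{2\delta},\qquad r^\beta\le\tau^{-m/2}r^{m+\beta}=\tau^{\beta/4}\le\tau^{2\delta}.
\end{equation}
By \eqref{kin}, $\int\sup_{s'\in I}|F_{s'}-F_t|^2d\nu\le C\tau$. This bounds the first term in \eqref{gauss}. It also shows that the set $Y$ on which $\sup_{s'\in I}|F_{s'}-F_t|>r/4$ has $\nu(Y)\le C\tau^{2\delta}$.

If $p\notin Y$ and $F_t(p)\in B_{r/4}(z)$, then $F_s(p)\in B_{r/2}(z)$. Using \eqref{loc} at the times $s$ and $t$, we get
$$\int_{F_t^{-1}(B_{r/4}(z))\setminus Y}|\xi_t-\xi_s|^2d\nu\le Cr^m\mathcal E_{t,r}(z).$$
Integrate with respect to $d\mu_t(z)$. Lemma \ref{iso}(b) and \eqref{glob} give $\int_{M\setminus Y}|\xi_t-\xi_s|^2d\nu\le Cr^\beta$, and \eqref{gauss} follows.

Since $\sin\alpha=\operatorname{Im}\Upsilon(\xi)$ and $\cos\alpha\ge\epsilon$, we can write $\alpha=a(F,\xi)$ with a Lipschitz function $a$ on $\R^n\times\Lambda^m\R^n$. Let $p\notin Y$, $z=F_t(p)$ and $f=(\alpha-a(z,\xi_z))^2$. Then $f\le C(|\xi-\xi_z|^2+r^2)$ on $B_{r/2}(z)$, and $f\le C$ everywhere. In the normal parametrization $\alpha$ solves the heat equation, so $f$ is a subsolution.

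For $s'\in I$, apply \eqref{mono} with the kernel centred at $(F_{s'}(p),s')$, starting from the time $t-2\tau$. At that time the kernel is at most $C\tau^{-m/2}$. Its centre lies within distance $r/4$ of $z$, so by (A2) its integral outside $B_{r/2}(z)$ is at most $C\tau r^{-2}$. With \eqref{loc} we obtain
$$\bigl(\osc_I\alpha(p,\cdot)\bigr)^2\le4\sup_{s'\in I}f(p,s')\le C\tau^{-m/2}r^m\mathcal E_{t,r}(F_t(p))+C\tau r^{-2}.$$
Integrating over $M\setminus Y$ and using \eqref{glob}, \eqref{exp} and the bound for $\nu(Y)$ proves \eqref{osc}.
\end{proof}

\noindent\textbf{Proof of Theorem A.}
Put $\gamma=2\delta/3$. After enlarging $C$, we need only consider time intervals of length at most $1$.

(a) The density $d\mu_t/d\nu=1/\Psi(\xi_t)$ is a Lipschitz function of $(F_t,\xi_t)$. So the claim follows from \eqref{gauss} and the Cauchy-Schwarz inequality.

(b) By monotone convergence, \eqref{osc} holds for all intervals $I\subset[0,T)$. Put
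$$Y_I=\{p\in M:\osc_I\alpha(p,\cdot)>\epsilon|I|^\gamma\}.$$
Chebyshev's inequality gives $\vol_0(Y_I)\le C|I|^{2\delta-2\gamma}=C|I|^\gamma$. Since $|\tan\alpha|\le1/\epsilon$, outside $Y_I$ we have, for $s,t\in I$,
$$\Bigl|\log\frac{d\mu_t}{d\mu_s}\Bigr|=\bigl|\log\cos\alpha(\cdot,s)-\log\cos\alpha(\cdot,t)\bigr|\le|I|^\gamma.$$

(c) The functions $\osc_{[t,T)}\alpha$ decrease as $t\to T$, and they tend to zero in $L^2$ by \eqref{osc}. Hence $\alpha(\cdot,t)$ converges almost everywhere to a function $\alpha_T$ with $\cos\alpha_T\ge\epsilon$. Define $\vol_T=\nu/\cos\alpha_T$. Convergence in total variation and the estimates at time $T$ follow by dominated convergence.\hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem B.}
(a) By \eqref{kin}, almost every trajectory has finite length, so $F_t\to F_T$ almost everywhere. By \eqref{gauss}, $\xi_t\to\xi_T$ in $L^2(\nu)$. Therefore the oriented varifolds $(F_t,\xi_t)_*\vol_t$ converge to $(F_T,\xi_T)_*\vol_T$. The associated currents converge to
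$$L_T(\omega)=\int_M\omega_{F_T}(\xi_T)\,d\vol_T,$$
which is an integral cycle by the Federer-Fleming closure theorem \cite[\S27]{simon}. By (A2) and Lemma \ref{iso}(b), the limit measure $\mu_T=(F_T)_*\vol_T$ satisfies $\mu_T(B_r(x))\le\Lambda r^m$ for all balls, and $\mu_T(B_r(x))\ge cr^m$ for $x\in\spt\mu_T$ and $r\le r_0$.

It remains to show that $\xi_T$ is a function of $F_T$. By \eqref{loc} and (A2),
$$\iint_{F_t(p),F_t(p')\in B_{r/2}(z)}|\xi_t(p)-\xi_t(p')|^2d\nu(p)\,d\nu(p')\le Cr^{2m}\mathcal E_{t,r}(z).$$
We integrate with respect to $d\mu_t(z)$ and use Lemma \ref{iso}(b) and \eqref{glob}. This gives
$$\iint_{|F_t(p)-F_t(p')|<r/4}|\xi_t(p)-\xi_t(p')|^2d\nu(p)\,d\nu(p')\le Cr^{m+\beta}.$$
By Fatou's lemma the same holds for $t=T$. Let $\Xi_r(x)$ be the $\nu$-average of $\xi_T$ over $F_T^{-1}(B_{r/4}(x))$. Jensen's inequality and the lower bound for $\mu_T$ give
$$\int_M|\xi_T-\Xi_r\circ F_T|^2d\nu\le Cr^\beta.$$
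Hence $\Xi_r$ converges in $L^2(\mu_T)$ to a field $\Xi$ with $\xi_T=\Xi\circ F_T$ almost everywhere. In particular $|\Xi|=1$ and $L_T=\Xi\,\mu_T$. So the mass measure of $L_T$ is $\mu_T$, and the limit varifold is the oriented varifold of $L_T$. The rate follows from Theorem A(a) with $\Omega=M$.

(b) If balls of radii $r_i$ cover $F_t(\Omega)$, then $c\vol_0(\Omega)\le\vol_t(\Omega)\le\Lambda\sum r_i^m$. This holds for $t=T$ as well.

(c) Define $E_T(x,r)$ by integration over $[T-r^2,T)$. For small $r$, $z\in B_r(x)$ and $t\in(T-r^2,T)$ we have
$$E_T(x,r)^2\le CE_t(z,2r)^2+C(T-t)r^{-2}.$$
Let $\{x_i\}\subset\spt\mu_T$ be $r$-separated. Average over $z\in B_r(x_i)$ with respect to $\mu_t$, sum over $i$, and let $t\to T$. By \eqref{glob} and the lower bound for $\mu_T$,
$$\sum_ir^mE_T(x_i,r)^2\le Cr^\beta.$$
So the set $\Sigma_r=\{x\in\spt\mu_T:E_T(x,r)^2>r^\beta\}$ is covered by $Cr^{\beta-m}$ balls of radius $r$. It follows that $\Sigma=\limsup_k\Sigma_{2^{-k}}$ has Hausdorff dimension at most $m-\beta\le m-\gamma$.

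Let $x\in\spt\mu_T\setminus\Sigma$. We apply Lemma \ref{iso}(c) at points of $L_s$ that converge to $x$ as $s\to T$. It gives $\mu_t(B_r(x))\ge cr^m$ for small $r$ and $t\in[T-cr^2,T)$. Hence, for large $k$, the minimizers in $E_T(x,2^{-k})$ and $E_T(x,2^{-k-1})$ differ by at most $C2^{-k\beta/2}$. They converge to some $\xi_*$, and $E_T(x,r;\xi_*)\to0$ as $r\to0$.

Every tangent flow at $(x,T)$ is a self-similar integral Brakke flow for $t<0$, with $H=z^\perp/2t$. At almost every time it is a varifold limit of a subsequence of the rescaled flows \cite{ilmanen}. By the decay just proved, its tangent planes are almost everywhere parallel to $\xi_*$. By Lemma \ref{energy} its mean curvature vanishes. Thus $z^\perp=0$ almost everywhere, and the tangent flow is supported in the linear subspace determined by $\xi_*$. By the constancy theorem \cite[\S41]{simon} its multiplicity is a constant integer. This integer is the Gaussian density at $(x,T)$, so the tangent flow is unique.\hfill$\square$

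\begin{thebibliography}{99}

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford Univ. Press, 2000.

\bibitem{ak} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. \textbf{185} (2000), 1--80.

\bibitem{brakke} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.

\bibitem{cqz} S.-C. Chang, H. Qiu and L. Zhang, \emph{Two-plane tangent flows and angle concentration for Legendrian and Lagrangian mean curvature flow}, arXiv:2612.01630.

\bibitem{chn} J. Cheeger, R. Haslhofer and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. \textbf{23} (2013), 828--847.

\bibitem{chenli} J. Chen and J. Li, \emph{Singularity of mean curvature flow of Lagrangian submanifolds}, Invent. Math. \textbf{156} (2004), 25--51.

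\bibitem{ds} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. \textbf{24} (2014), 1831--1884.

\bibitem{huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem{ilmanen} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.

\bibitem{js} R. Jerrard and H. M. Soner, \emph{Functions of bounded higher variation}, Indiana Univ. Math. J. \textbf{51} (2002), 645--677.

\bibitem{ls} Y. Li and G. Sz\'ekelyhidi, \emph{Singularity formations in Lagrangian mean curvature flow}, arXiv:2410.22172.

\bibitem{lw} Y. T. Liu and M. Workman, \emph{Parabolic rectifiability of the Brakke flow}, arXiv:2606.22441.

\bibitem{lss} J. D. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

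\bibitem{ms} J. Metzger and F. Schulze, \emph{No mass drop for mean curvature flow of mean convex hypersurfaces}, Duke Math. J. \textbf{142} (2008), 283--312.

\bibitem{mr} T. Miura and F. Rupp, \emph{Calibration energy and mean curvature flow}, arXiv:2606.04586.

\bibitem{mss} N. M. M{\o}ller, A. Savas-Halilaj and K. Smoczyk, \emph{Ancient solutions of mean curvature flow in a slab}, arXiv:2611.32887.

\bibitem{neves} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007), 449--484.

\bibitem{nevessurvey} A. Neves, \emph{Recent progress on singularities of Lagrangian mean curvature flow}, arXiv:1012.2055.

\bibitem{openai} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint (2026), github.com/openai/math.

\bibitem{payne} A. Payne, \emph{Mass drop and multiplicity in mean curvature flow}, arXiv:2009.14163.

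\bibitem{simon} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{3}, 1983.

\bibitem{smoczyk} K. Smoczyk, \emph{Local non-collapsing of volume for the Lagrangian mean curvature flow}, arXiv:1801.07303.

\bibitem{stolarski} M. Stolarski, \emph{On the structure of singularities of weak mean curvature flows with mean curvature bounds}, arXiv:2311.16262.

\bibitem{wang} M.-T. Wang, \emph{Mean curvature flow of surfaces in Einstein four-manifolds}, J. Differential Geom. \textbf{57} (2001), 301--338.

\bibitem{white} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997), 1--35.

\end{thebibliography}

\end{document}
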